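\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}

\title{Linear Programming and Minimum Cost Flow\\ in Time Linear in the Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a linear program with $n$ variables and bit size $L$ can be solved exactly in $\tO(n^{\omega_*}L)$ \emph{bit} operations, where $\omega_*<2.372$ is the exponent of linear programming at low precision. Interior point methods use this many \emph{arithmetic} operations on $L$-bit numbers, so the best previous bound was $\tO(n^{\omega_*}L^2)$. For programs with small integer coefficients, this improves the running time of exact linear programming from $\tO(n^{\omega_*+2})$ to $\tO(n^{\omega_*+1})$. We also solve minimum cost flow with capacities up to $U$ and costs up to $C$ in $m^{1+o(1)}\log(UC)$ time, without unit-cost arithmetic on long numbers. This replaces the product $\log U\cdot\log C$ by a sum and is optimal up to the $m^{o(1)}$ factor.

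Both algorithms repeat a step that solves one problem with $O(\log n)$-bit data and learns, for every coordinate at once, one more digit of an upper bound on either its primal value or its dual slack. For general linear programs we arrange these steps recursively, as in fast GCD algorithms, so that long numbers are rarely touched. For flows, each step needs only a few digits of each input number.
\end{abstract}

\section{Introduction}

The fastest algorithms for linear programming pay for the size of their input numbers twice. On an instance of bit size $L$, an interior point method takes a number of iterations proportional to $L$, and each iteration computes with numbers of about $L$ bits. The resulting factor $L^2$ already appears in Karmarkar's running time~\cite{Kar84}, and it is still present in the algorithms that run in matrix multiplication time~\cite{CLS19,Bra20,GPV23}. It is not a lower-order term: even when all coefficients are $0$ or $\pm1$, the parameter $L$ can be as large as $n\log n$.

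For network problems, the classical remedy is scaling~\cite{EK72,Gab85}. Axiotis, M\k{a}dry and Vladu~\cite{AMV20}, for example, run their interior point method for unit-capacity minimum cost flow only on polynomially bounded costs. They handle costs up to $W$ with $O(\log W)$ scaling phases, and point out that the dependence on $\log W$ would otherwise be superlinear. This remedy has two limits. When both capacities and costs are large, two scaling loops are nested and their lengths multiply. For a general linear program, the constraint matrix itself cannot be revealed one bit at a time, since rounding it can change the feasible region completely.

\subsection{Our Contributions}

We give a scaling method for general linear programs. It reduces an instance with $n$ variables and bit size $L$, deterministically, to $O(L)$ well-conditioned linear programs with $O(\log n)$-bit data, and uses $\tO(n^\omega L)$ further bit operations. Combined with the solver of~\cite{GPV23}, it gives the following results. Here $\omega_*=\max\{\omega,\,5/2-\alpha/2,\,13/6\}<2.372$, where $\omega$ and $\alpha$ are the matrix multiplication exponent and its dual.
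\begin{itemize}
\item An exact optimal solution can be found in $\tO(n^{\omega_*}L)$ bit operations (Theorem~\ref{thm:exact}). To our knowledge, the best previous bound was $\tO(n^{\omega_*}L^2)$. For $b$-bit coefficients the improvement is from $\tO(n^{\omega_*+2}b^2)$ to $\tO(n^{\omega_*+1}b)$.
\item If the usual condition measures of the program are at most $2^\ell$, a solution with $\ell$ bits of accuracy can be found in $\tO(n^{\omega_*}\ell)$ bit operations (Theorem~\ref{thm:approx}). The previous bound was quadratic in $\ell$~\cite{GPV23}.
\end{itemize}
Thus, up to the difference between $\omega_*$ and $\omega$, solving a linear program to a given precision costs about as much as multiplying two matrices at that precision.

Our second algorithm concerns the minimum cost flow problem with arbitrary integer capacities and costs.
\begin{itemize}
\item A minimum cost flow can be found deterministically in $m^{1+o(1)}\log(UC)$ time on a machine with logarithmic word length (Theorem~\ref{thm:flow}). The previous bound was $m^{1+o(1)}\log U\log C$~\cite{CKL22,BCK23}.
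\end{itemize}
An instance can have $\Omega(m\log(UC))$ bits, so this dependence on $U$ and $C$ is best possible.

The first ingredient is a step that we call a \emph{split}. By solving one low-precision linear program, it certifies for \emph{every} coordinate that either its primal value or its dual value is small. We then rescale all coordinates, and after $O(L)$ such rounds the support of the solution is known. A split depends only on the first $O(\log n)$ bits of the orthogonal projector onto the rescaled feasible subspace.

The second ingredient is that the next $t$ splits depend only on the first $O(t+\log n)$ bits of that projector. We can therefore compute $t/2$ rounds recursively from a truncated projector, apply their combined rescaling in one batch, and recurse on the other $t/2$ rounds. Precision $t$ is then needed only $O(L/t)$ times.

For flows we cannot afford dense projectors. Instead, we show that the split of an arc can be read off a graph minor formed by the arcs of similar scale. The demands and costs of this minor are determined by a constant number of digits of the input, through modular arithmetic.

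These are results on bit complexity. We do not reduce the number of arithmetic operations in the unit-cost model, and we gain nothing when $L$ is polylogarithmic.

\subsection{Previous Work}

After the algorithms of Khachiyan~\cite{Kha79}, Karmarkar~\cite{Kar84}, Renegar~\cite{Ren88} and Vaidya~\cite{Vai89}, the number of arithmetic operations for linear programming was brought down to $\tO(n^{\omega_*}L)$ by Cohen, Lee and Song~\cite{CLS19}; see also~\cite{Bra20,JSWZ21}. Ghadiri, Peng and Vempala~\cite{GPV23} analyzed the precision this approach needs, and proved a bound on the number of bit operations that is quadratic in the number of bits. Theirs is the closest earlier result. Strongly polynomial algorithms avoid one factor of $L$, but they either restrict the matrix~\cite{Tar86,VY96,DNV20} or have a very large exponent, such as $50$ in the recent preprint~\cite{SP26}. Iterative refinement~\cite{GSW16} also works with a low-precision solver. There the matrix stays fixed, so the solver has to cope with its conditioning.

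Rescaling the coordinates of a subspace once they are known to be small is Chubanov's idea~\cite{Chu15}. It was extended to maximum support problems in~\cite{DVZ20,PS22}. A step of those algorithms is guaranteed to rescale only one coordinate, while ours classifies all of them. Finding a maximum support with one auxiliary program goes back to Freund, Roundy and Todd~\cite{FRT85}, and our auxiliary programs are bounded versions of that idea. Our recursion on precision follows the Knuth--Sch\"onhage GCD algorithm~\cite{Knu70,Sch71}, which has also been used for lattice reduction~\cite{NSV11}. The stability of recursive matrix inversion is due to Demmel, Dumitriu and Holtz~\cite{DDH07}.

For minimum cost flow, the $m^{4/3+o(1)}\log W$ bound of~\cite{AMV20} was followed by almost-linear time algorithms for polynomially bounded data~\cite{CKL22,BCK23}, which we use as a black box. Orlin's algorithm~\cite{Orl93} takes $\tO(m^2)$ operations on long numbers. Our analysis uses a proximity argument in the style of Tardos~\cite{Tar85}, and grouping variables by scale is familiar from the layered method of Vavasis and Ye~\cite{VY96}.

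\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes notation and states the solvers we call. Section~\ref{sec:basic} introduces splits and a basic rescaling method, whose cost is still quadratic in $L$. Section~\ref{sec:fast} makes this cost linear. Section~\ref{sec:recover} turns the rescaling into a solution and proves the two theorems on linear programming. Section~\ref{sec:flow} treats minimum cost flow and can be read on its own.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

\paragraph{Vectors and matrices.} Inequalities between vectors hold entrywise, and $\one$ is the all-ones vector. For a matrix, $\|\cdot\|$ is the spectral norm. For an integer matrix $M$, we write $\Delta(M)\ge1$ for the largest absolute value of a subdeterminant, counting the empty one. A \emph{$p$-bit number} is an integer multiple of $2^{-p}$ of absolute value at most $2^p$.

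\paragraph{Subspaces.} For a subspace $V\subseteq\R^n$, let $P_V$ be the orthogonal projector onto $V$, and let $V_+$ be the set of nonnegative vectors in $V$. An \emph{$\eta$-projector} of $V$ is a symmetric matrix $\tP$ of $O(\log(n/\eta))$-bit numbers with $\|\tP-P_V\|\le\eta$. Rounding the entries turns any symmetric matrix within distance $\eta/2$ of $P_V$ into an $\eta$-projector.

\paragraph{Model of computation.} We use a random access machine whose word length is logarithmic in the input length, so time and bit operations agree up to polylogarithmic factors. The notation $\tO$ hides factors polylogarithmic in the dimension and in the \emph{number of bits}. We fix $\omega$ so that $n\times n$ matrices can be multiplied with $O(n^\omega)$ ring operations. Matrices of $p$-bit numbers can then be multiplied exactly in $\tO(n^\omega p)$ bit operations. Similarly, $\alpha$ is such that multiplying an $n\times n^\alpha$ matrix by an $n^\alpha\times n$ matrix takes $\tO(n^2)$ ring operations.

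\subsection{Linear Programming}

We consider programs of the form
\begin{equation}\label{eq:lp}
\min\{c^\top x:\ Ax=b,\ x\ge0\},
\end{equation}
where $A$ has $n$ columns and at most $n$ rows. For integer data, the \emph{bit size} $L$ is a given integer with $2^L\ge\max\{n,\Delta(A),\|b\|_\infty,\|c\|_\infty\}$. We use the following standard consequence of Farkas' lemma and Cramer's rule~\cite{Sch86}.

\begin{lemma}\label{lem:circuit}
Let $M$ be an integer matrix and $V=\ker M$. For each index $i$, exactly one of $V_+$ and $(V^\perp)_+$ contains a vector $x$ with $x_i>0$. This vector can be chosen so that $x_i\ge\|x\|_\infty/\Delta(M)$.
\end{lemma}

For the second claim, take $x$ of minimal support. Its entries are then proportional to subdeterminants of $M$.

\begin{definition}[Well-conditioned system]
A \emph{well-conditioned system} of size $n$ is a system $Gz\ge h$ with $O(n)$ variables and inequalities and with $O(\log n)$-bit coefficients, such that
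\begin{enumerate}
\item it includes lower and upper bounds on all variables, and
\item some $z$ satisfies $Gz\ge h+\gamma\one$, for a known $\gamma=n^{-O(1)}$.
\end{enumerate}
To solve it is to find a vector of $O(\log n)$-bit numbers with $Gz\ge h$.
\end{definition}

We need the linear programming theorem of~\cite{GPV23} only in the case where all of its parameters are polynomially bounded.

\begin{theorem}[\cite{GPV23}]\label{thm:gpv}
Suppose that the data of~\eqref{eq:lp} are $O(\log n)$-bit numbers, and that $A$ has full row rank and condition number $n^{O(1)}$. Suppose that all feasible points have norm $n^{O(1)}$, and that some feasible point is at least $n^{-O(1)}\one$. Then, for any $\gamma=n^{-O(1)}$, one can find $x\ge0$ with $\|Ax-b\|_2\le\gamma$ and cost within $\gamma$ of optimal in $\tO(n^{\omega_*})$ bit operations.
\end{theorem}

This solves a well-conditioned system in $\tO(n^{\omega_*})$ bit operations. Indeed, shift the variables to make them nonnegative, tighten each inequality by $\gamma/2$, and add slack variables. The resulting matrix $[G\ \ {-I}]$ has its singular values in $[1,n^{O(1)}]$, and a sufficiently accurate solution satisfies the original inequalities.

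We say that a task can be done \emph{within budget $\ell$} if a deterministic algorithm performs it by solving $O(\ell)$ well-conditioned systems of size $O(n)$ and using $\tO(n^\omega\ell)$ other bit operations.

\subsection{Minimum Cost Flow}

An instance consists of a directed graph with $m$ arcs, integer capacities $0\le u_e\le U$, integer costs $|c_e|\le C$, and integer demands $|d_v|\le mU$, where $U,C\ge2$. A flow \emph{routes} $d$ if inflow minus outflow equals $d_v$ at each vertex $v$. The goal is a flow $0\le f\le u$ that routes $d$ and minimizes $c^\top f$.

\begin{theorem}[\cite{BCK23}]\label{thm:flowsolver}
If $U$ and $C$ are $m^{O(1)}$, an integral minimum cost flow can be found deterministically in $m^{1+o(1)}$ time.
\end{theorem}

\section{Linear Programming by Simultaneous Rescaling}\label{sec:basic}

In this section and the next, we work with a subspace $V\subseteq\R^n$. The aim is to learn which coordinates can be positive in $V_+$. Let $\eps$ be the power of two in $(\frac1{16n},\frac1{8n}]$, and set
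\[
R=37n/\eps,\qquad Z=nR,\qquad \eta_0=\eps/(8Z).
\]

\subsection{Splits}

\begin{definition}[Split]\label{def:split}
A set $S\subseteq\{1,\dots,n\}$ is a \emph{split} of $V$ if there are vectors $u\in V$ and $v\in V^\perp$, with all entries in $[-\eps,Z]$, such that $v_i\ge1$ for $i\in S$ and $u_i\ge1$ for $i\notin S$.
\end{definition}

\begin{lemma}\label{lem:small}
Let $S$ be a split of $V$. If $x\in V_+$ and $i\in S$, then $x_i\le\|x\|_\infty/4$. If $s\in(V^\perp)_+$ and $i\notin S$, then $s_i\le\|s\|_\infty/4$.
\end{lemma}
\begin{proof}
We have $0=\langle x,v\rangle\ge x_i-n\eps\|x\|_\infty$, and $n\eps\le1/8$. The second claim follows in the same way from $0=\langle s,u\rangle$.
\end{proof}

The next lemma shows that every subspace has a split, and that finding one needs only low precision. No condition number of $V$ enters.

\begin{lemma}[Finding a split]\label{lem:find}
Given an $\eta_0$-projector $\tP$ of $V$, a split of $V$ can be found by solving one well-conditioned system and using $\tO(n^2)$ other bit operations.
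\end{lemma}
\begin{proof}
Consider the system
\begin{equation}\label{eq:splitsys}
4\cdot\one\le z\le R\cdot\one,\qquad \tP z\ge-\tfrac\eps2\one,\qquad z-\tP z\ge-\tfrac\eps2\one.
\end{equation}
Note that any $z$ with $\|z\|_\infty\le R$ satisfies
\begin{equation}\label{eq:projerr}
\|(\tP-P_V)z\|_\infty\le\eta_0\,nR=\eps/8.
\end{equation}

We first show that~\eqref{eq:splitsys} is well-conditioned. Let $\delta=\eps/4$, and minimize $\sum_i\big(\delta u_i-9\ln(u_i+\delta)\big)$ over $u\in V$ with $u>-\delta\one$. The domain contains $0$, and each term tends to $+\infty$ at both ends of $(-\delta,\infty)$, so a minimizer $u$ exists. By optimality, the vector $v$ with $v_i=9/(u_i+\delta)-\delta$ lies in $V^\perp$. Thus $u,v>-\delta\one$ and
\[
(u_i+\delta)(v_i+\delta)=9\quad\text{for all }i.
\]
Let $z^0=u+v$. The arithmetic--geometric mean inequality gives $z^0_i\ge6-2\delta\ge5$. Summing the displayed equations and using $\langle u,v\rangle=0$ gives $\delta\sum_iz^0_i\le9n$, so $z^0_i\le36n/\eps$. Since $P_Vz^0=u$ and $z^0-P_Vz^0=v$, the bound~\eqref{eq:projerr} shows that $z^0$ satisfies~\eqref{eq:splitsys} with slack at least $\eps/8$.

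Now let $z$ be any solution, and return $S=\{i:(\tP z)_i<2\}$. To see that $S$ is a split, redefine $u=P_Vz$ and $v=z-u$. By~\eqref{eq:projerr}, both vectors are at least $-\eps\one$. Their entries are at most $\|z\|_2\le Z$. If $i\notin S$ then $u_i\ge2-\eps/8\ge1$. If $i\in S$ then $v_i\ge4-2-\eps/8\ge1$.
\end{proof}

\subsection{Vanilla Rescaling Method}

A \emph{round} finds a split and multiplies its coordinates by $4$.

\begin{definition}[Rescaling sequence]
Given sets $S_1,\dots,S_t$, let $k_i(\tau)$ be the number of sets among $S_1,\dots,S_\tau$ that contain $i$, and let $D_\tau=\diag(4^{k_i(\tau)})$. The sets form a \emph{rescaling sequence} for $V$ if $S_{\tau+1}$ is a split of $D_\tau V$ for all $0\le\tau<t$.
\end{definition}

\begin{lemma}[Progress lemma]\label{lem:progress}
Let $S_1,\dots,S_t$ be a rescaling sequence for $V$. For all $x\in V_+$, all $s\in(V^\perp)_+$ and all $i$,
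\[
x_i\le4^{-k_i(t)}\|x\|_\infty\qquad\text{and}\qquad s_i\le4^{-(t-k_i(t))}\|s\|_\infty.
\]
\end{lemma}
\begin{proof}
The vector $D_\tau x$ lies in $(D_\tau V)_+$. Passing to $D_{\tau+1}x$ multiplies its coordinates in $S_{\tau+1}$ by $4$, which by Lemma~\ref{lem:small} does not increase its $\ell_\infty$ norm. Hence $\|D_tx\|_\infty\le\|x\|_\infty$.

Likewise, $4^\tau D_\tau^{-1}s$ is a nonnegative vector in $(D_\tau V)^\perp$, and the next round multiplies its coordinates outside $S_{\tau+1}$ by $4$. Hence $\|4^tD_t^{-1}s\|_\infty\le\|s\|_\infty$.
\end{proof}

Each round therefore improves one of the two bounds of every coordinate. By Lemma~\ref{lem:circuit}, $O(\log\Delta(M))$ rounds reveal the support of $(\ker M)_+$. The obvious implementation is still quadratic in the number of rounds $t$. The matrix $D_\tau$ can have condition number $4^\tau$, so computing even a few bits of the projector of $D_\tau V$ takes $\Omega(\tau)$ bits of the projector of $V$.

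\section{A Faster Algorithm for Linear Programming}\label{sec:fast}

We now compute a rescaling sequence of length $t$ at a cost nearly linear in $t$. In Section~\ref{sec:proj} we bound the precision lost when a projector is rescaled. In Section~\ref{sec:rec} we use this bound to run the rounds recursively.

\subsection{Rescaling a Projector}\label{sec:proj}

We need to invert an ill-conditioned matrix at a cost nearly linear in the logarithm of its condition number. The following lemma is essentially in~\cite{DDH07}; we give a proof in Appendix~\ref{app:inv}.

\begin{lemma}\label{lem:inv}
Let $\kappa\ge2$ and $\eta\le1/2$. Let $H$ be a symmetric $n\times n$ matrix of $O(\log(n\kappa/\eta))$-bit numbers with eigenvalues in $[1/\kappa,\kappa]$. A symmetric $X$ with $\|X-H^{-1}\|\le\eta$ can be computed in $\tO(n^\omega\log(\kappa/\eta))$ bit operations.
\end{lemma}

\begin{lemma}[Rescaling lemma]\label{lem:rescale}
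Let $K\ge4$, and let $D$ be a diagonal matrix whose diagonal entries are powers of two in $[1,K]$. Given an $\eta$-projector $\tP$ of $V$ with $\eta\le1/(100K^2)$, a symmetric matrix within distance $K^6\eta$ of $P_{DV}$ can be computed in $\tO(n^\omega\log(1/\eta))$ bit operations.
\end{lemma}
\begin{proof}
Write $P=P_V=YY^\top$, where $Y$ has orthonormal columns, and let $H=PD^2P+I-P$. The eigenvalues of $H$ lie in $[1,K^2]$, and $H^{-1}=Y(Y^\top D^2Y)^{-1}Y^\top+I-P$. Therefore
\[
P_{DV}=DY(Y^\top D^2Y)^{-1}Y^\top D=DPH^{-1}PD.
\]
Compute $\widetilde H=\tP D^2\tP+I-\tP$ exactly. We have $\|\widetilde H-H\|\le4K^2\eta\le1/2$. So the eigenvalues of $\widetilde H$ lie in $[1/2,2K^2]$, and $\|\widetilde H^{-1}-H^{-1}\|\le8K^2\eta$. By Lemma~\ref{lem:inv} we obtain a symmetric $X$ with $\|X-H^{-1}\|\le9K^2\eta$. We return $D\tP X\tP D$, whose distance from $P_{DV}$ is at most
\[
K^2\big(\|\tP\|^2\,\|X-H^{-1}\|+\|\tP H^{-1}\tP-PH^{-1}P\|\big)\le K^2(10K^2\eta+3\eta)\le K^6\eta.\qedhere
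\]
\end{proof}

The first projector is obtained from the input. Call a matrix \emph{$\ell$-bounded} if its entries are $\ell$-bit numbers and its nonzero singular values are at least $2^{-\ell}$. An integer matrix $M$ with $n$ columns is $O(\log(n\Delta(M)))$-bounded. Indeed, its smallest nonzero singular value is at least that of a maximal nonsingular submatrix, and the entries of the inverse of that submatrix are at most $\Delta(M)$ in absolute value.

\begin{lemma}[Initialization]\label{lem:init}
If $M$ is $\ell$-bounded, with $n$ columns and $O(n)$ rows, then an $\eta$-projector of $\ker M$ can be computed in $\tO(n^\omega(\ell+\log(1/\eta)))$ bit operations.
\end{lemma}
\begin{proof}
Let $\lambda$ be the smallest power of two that is at least $4^{\ell+1}/\eta$. The matrix $(I+\lambda M^\top M)^{-1}$ is the identity on $\ker M$, and has norm at most $\eta/4$ on the orthogonal complement. Apply Lemma~\ref{lem:inv} with error $\eta/4$, and round.
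\end{proof}

\subsection{Executing the Rounds Recursively}\label{sec:rec}

Define $\eta_t=2^{-14t}\eta_0$. The procedure is shown in Figure~\ref{fig:rounds}.

\begin{figure}[ht]
\fbox{\begin{minipage}{0.96\textwidth}
\vspace{4pt}
$\textsc{Rounds}(\tP,t)$
\begin{itemize}
\item Given a power of two $t$ and an $\eta_t$-projector $\tP$ of $V$.
\item Returns a rescaling sequence of length $t$ for $V$.
\end{itemize}
\begin{enumerate}
\item If $t=1$, return the split given by Lemma~\ref{lem:find}.
\item Round $\tP$ to an $\eta_{t/2}$-projector $\tP_1$ of $V$.
\item $S_1,\dots,S_{t/2}\leftarrow\textsc{Rounds}(\tP_1,t/2)$.
\item Apply Lemma~\ref{lem:rescale} to $\tP$ and $D_{t/2}$. Round the result to an $\eta_{t/2}$-projector $\tP_2$ of $D_{t/2}V$.
\item $S_{t/2+1},\dots,S_t\leftarrow\textsc{Rounds}(\tP_2,t/2)$.
\item Return $S_1,\dots,S_t$.
\end{enumerate}
\vspace{2pt}
\end{minipage}}
\caption{Rescaling with recursive precision}\label{fig:rounds}
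\end{figure}

\begin{theorem}\label{thm:rounds}
The procedure \textsc{Rounds} returns a rescaling sequence for $V$. It solves $t$ well-conditioned systems and uses $\tO(n^\omega t)$ other bit operations.
\end{theorem}
\begin{proof}
We argue by induction on $t$. The case $t=1$ is Lemma~\ref{lem:find}, so let $t\ge2$. Step 2 is possible because $\eta_t\le\eta_{t/2}/2$. In step 4, the entries of $D_{t/2}$ lie in $[1,K]$ for $K=2^t\ge4$, and $\eta_t\le1/(100K^2)$. So Lemma~\ref{lem:rescale} applies, and its error is at most
\[
2^{6t}\eta_t=2^{-8t}\eta_0\le\tfrac12\,2^{-7t}\eta_0=\eta_{t/2}/2.
\]
By induction, step 3 returns a rescaling sequence for $V$, and step 5 returns one for $D_{t/2}V$. Both statements are about the exact subspaces, so the concatenation is a rescaling sequence for $V$.

A call with parameter $t'$ works with $O(t'+\log n)$-bit matrices, and uses $\tO(n^\omega t')$ bit operations outside its recursive calls. There are $t/t'$ such calls for each of the $1+\log_2t$ values of $t'$.
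\end{proof}

\section{Recovering the Solution}\label{sec:recover}

The procedure \textsc{Rounds} returns only sets of coordinates. We now show that these sets suffice to compute a solution.

\subsection{Finding a Positive Vector}

The vectors $u$ that witness the splits are never computed to high precision. Still, a suitable combination of them is positive, and we can estimate its entries from the sets alone.

\begin{lemma}[Balancing lemma]\label{lem:balance}
Suppose that $V$ contains a vector in $[4^{-\ell},1]^n$. Let $S_1,\dots,S_t$ be a rescaling sequence for $V$ with $t\ge2\ell$ and $t\geq 1$, and define
\[
\sigma_i=\sum_{\tau=0}^{t-1}2^\tau4^{-k_i(\tau)}\in[1,2^t].
\]
Then $V$ contains a vector $w$ with $\sigma_i/4\le w_i\le Z\sigma_i$ for all $i$.
\end{lemma}
\begin{proof}
Let $u^{(\tau)}\in D_\tau V$ be the vector from Definition~\ref{def:split} for the split $S_{\tau+1}$. Set
\[
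w=\sum_{\tau=0}^{t-1}2^\tau D_\tau^{-1}u^{(\tau)}\in V.
\]
Fix $i$, and let $a_\tau=2^\tau4^{-k_i(\tau)}$. Then $w_i=\sum_{\tau<t}a_\tau u^{(\tau)}_i\le Z\sigma_i$.

Let $\sigma^-$ be the sum of $a_\tau$ over those $\tau<t$ with $i\in S_{\tau+1}$, and let $\sigma^+=\sigma_i-\sigma^-$. We have $a_{\tau+1}=a_\tau/2$ if $i\in S_{\tau+1}$, and $a_{\tau+1}=2a_\tau$ otherwise. Telescoping gives
\[
a_t-a_0=\sigma^+-\sigma^-/2.
\]
Lemma~\ref{lem:progress} gives $k_i(t)\le\ell$, so $a_t\ge1=a_0$. Hence $\sigma^-\le2\sigma^+$, and
\[
w_i\ge\sigma^+-\eps\sigma^-\ge\tfrac34\sigma^+\ge\sigma_i/4.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:positive}
Let $M$ be $\ell$-bounded, with $n$ columns and $O(n)$ rows, where $\ell\ge\log_2n$. Suppose that $\ker M$ contains a vector in $[2^{-\ell},1]^n$, and let $p=O(\ell)$. Within budget $\ell$, we can compute a vector $\tilde x$ of $O(\ell)$-bit numbers such that $\|\tilde x-x\|_\infty\le2^{-p}$ for some $x\in\ker M$ with $\one\le x\le2^{O(\ell)}\one$.
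\end{lemma}
\begin{proof}
Let $V=\ker M$, and let $t\in[2\ell,4\ell]$ be a power of two. Compute a rescaling sequence of length $t$ by Lemma~\ref{lem:init} and Theorem~\ref{thm:rounds}. Evaluate each $\sigma_i$ in floating point with $O(\log t)$-bit mantissas, and choose a power of two $\rho_i\ge1$ with $\rho_i\le\sigma_i\le4\rho_i$. By Lemma~\ref{lem:balance}, the subspace $V'=\diag(\rho)^{-1}V$ contains a vector $w'\in[1/4,4Z]^n$.

Lemmas~\ref{lem:init} and~\ref{lem:rescale}, with $D=2^t\diag(\rho)^{-1}$, give $P_{V'}$ to any accuracy $2^{-O(\ell)}$. Round it to a $1/(100nZ)$-projector $\tP'$, and solve
\[
-5Z\cdot\one\le z\le5Z\cdot\one,\qquad\tP'z\ge\tfrac18\one.
\]
Within these bounds on $z$ we have $\|(\tP'-P_{V'})z\|_\infty\le1/20$. So $w'$ satisfies the system with constant slack, and the system is well-conditioned. For the same reason, any solution has $P_{V'}z\ge\one/16$. The vector $x=16\diag(\rho)P_{V'}z$ has the required properties, and we approximate it using the accurate version of $P_{V'}$.
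\end{proof}

\subsection{Wrapping Up}

To pass from an approximate kernel vector to an exact one, we use standard modular linear algebra. The proof is in Appendix~\ref{app:exact}.

\begin{lemma}\label{lem:modular}
Let $M$ be an integer matrix with $O(n)$ rows and columns and with $n\Delta(M)\le2^\ell$. In $\tO(n^\omega\ell)$ bit operations we can find a nonsingular submatrix $M_{IJ}$ of maximum size, and solve $M_{IJ}x=r$ exactly for a given vector $r$ of $O(\ell)$-bit numbers.
\end{lemma}

\begin{lemma}[Maximum support]\label{lem:maxsupp}
Let $M$ be an integer matrix with $n$ columns, $O(n)$ rows and $n\Delta(M)\le2^\ell$. Within budget $\ell$, we can compute a rational vector of maximum support in $(\ker M)_+$.
\end{lemma}
\begin{proof}
Let $B$ be the maximum support. Compute a rescaling sequence for $\ker M$ whose length $t$ is a power of two in $(\ell,2\ell]$. By Lemmas~\ref{lem:circuit} and~\ref{lem:progress}, we have $4^{k_i(t)}\le\Delta(M)<2^t$ if $i\in B$, and $4^{t-k_i(t)}\le\Delta(M)<2^t$ if $i\notin B$. Hence $B=\{i:k_i(t)<t/2\}$. If $B$ is empty we return $0$.

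Otherwise, restrict $M$ to the columns in $B$ and call the result $M'$. Scale the vectors of Lemma~\ref{lem:circuit} for $i\in B$ to unit $\ell_\infty$ norm and average them. This gives a vector of $\ker M'$ with all entries in $[2^{-\ell},1]$. So Lemma~\ref{lem:positive} yields a vector $\tilde x$ within distance $2^{-\ell-1}$ of some $x\in\ker M'$ with $x\ge\one$.

Let $M'_{IJ}$ be a nonsingular submatrix of maximum size, and let $N=B\setminus J$. The kernel of $M'$ is described by the equation $x_J=Fx_N$, where $F=-(M'_{IJ})^{-1}M'_{IN}$. By Cramer's rule, the entries of $F$ are at most $\Delta(M)$ in absolute value. Set $x'_N=\tilde x_N$, and compute $x'_J=F\tilde x_N$ by Lemma~\ref{lem:modular}. Then $x'\in\ker M'$ and $\|x'-x\|_\infty\le n\Delta(M)2^{-\ell-1}\le1/2$, so $x'>0$. Extend $x'$ by zeros.
\end{proof}

For $\gamma\ge0$, let $M_\gamma$ be the matrix of the following homogeneous system in the variables $(x,y^+,y^-,s,g,\tau)$:
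\begin{equation}\label{eq:hom}
Ax=b\tau,\qquad A^\top(y^+-y^-)+s=c\tau,\qquad c^\top x-b^\top(y^+-y^-)+g=\gamma\tau.
\end{equation}
Its nonnegative solutions with $\tau=1$ correspond to the feasible primal-dual pairs of~\eqref{eq:lp} with duality gap at most $\gamma$.

\begin{theorem}\label{thm:exact}
Given a linear program~\eqref{eq:lp} with integer data and bit size $L$, we can find an exact optimal primal-dual pair, or determine that the program is infeasible or unbounded, within budget $L$. In particular, $\tO(n^{\omega_*}L)$ bit operations suffice.
\end{theorem}
\begin{proof}
Expand a subdeterminant of $M_0$ along the last row and the column of $\tau$, if it contains them. This gives $O(n^2)$ terms. Each is a product of at most two entries of size at most $2^L$ and at most two subdeterminants of $A$. Hence $\Delta(M_0)\le2^{O(L)}$, and we can apply Lemma~\ref{lem:maxsupp} to $M_0$.

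If the vector returned has $\tau>0$, dividing it by $\tau$ gives an optimal pair. Otherwise, by strong duality, \eqref{eq:lp} has no optimal solution. In that case we apply Lemma~\ref{lem:maxsupp} to $[A\ \ {-b}]$. The program is unbounded if the last coordinate of the result is positive, and infeasible if it is zero. The bound on bit operations follows from Theorem~\ref{thm:gpv}.
\end{proof}

When the program is reasonably conditioned, the running time depends on the desired accuracy and not on the subdeterminants.

\begin{theorem}\label{thm:approx}
Let $\ell\ge\log_2n$. Suppose that the data of~\eqref{eq:lp} are $\ell$-bit numbers, and that $A$ has full row rank with singular values at least $2^{-\ell}$. Suppose that all feasible points are at most $2^\ell\one$, and that some feasible point $x^0$ is at least $2^{-\ell}\one$. Within budget $\ell$, and hence in $\tO(n^{\omega_*}\ell)$ bit operations, we can find a point within distance $2^{-\ell}$ of a feasible solution whose cost is within $2^{-\ell}$ of optimal.
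\end{theorem}
\begin{proof}
Let $\gamma=2^{-\ell}$. For any right-hand side $(r_1,r_2,r_3)$, the linear system with matrix $M_\gamma$ has the solution
\[
x=A^\top(AA^\top)^{-1}r_1,\qquad s=r_2,\qquad g=r_3-c^\top x,
\]
with all other variables zero. Its norm is at most $2^{O(\ell)}\|r\|_2$, so $M_\gamma$ is $O(\ell)$-bounded.

Let $\mu=\gamma/(2n)$, and let $x$ minimize $c^\top x-\mu\sum_i\ln x_i$ over the feasible region. By optimality, the vector $s$ with $s_i=\mu/x_i$ equals $c-A^\top y$ for some $y$. We have
\[
\langle s,x^0\rangle=n\mu+c^\top(x^0-x)\le2^{O(\ell)},
\]
so $s\le2^{O(\ell)}\one$. Since $x\le2^\ell\one$ and $x_is_i=\mu$, all entries of $x$ and $s$ lie between $2^{-O(\ell)}$ and $2^{O(\ell)}$. Also $\|y\|_2\le2^\ell\|c-s\|_2\le2^{O(\ell)}$.

Taking $y^\pm=\max\{\pm y,0\}+\one$, $g=\gamma/2$ and $\tau=1$ gives a positive solution of~\eqref{eq:hom} whose entries are within a factor $2^{O(\ell)}$ of each other. So we can apply Lemma~\ref{lem:positive} to $M_\gamma$. We return the $x$-part of its output divided by the $\tau$-part.
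\end{proof}

\section{Minimum Cost Flow in $m^{1+o(1)}\log(UC)$ Time}\label{sec:flow}

For flows we keep the idea of improving one of two bounds for every coordinate in each round, but we replace the projector by graph minors. We start and finish with a feasibility problem, which ordinary bit scaling handles (Appendix~\ref{app:feas}).

\begin{lemma}\label{lem:feas}
An integral flow that routes $d$ and respects the capacities can be found, or shown not to exist, in $m^{1+o(1)}\log U$ time.
\end{lemma}

\paragraph{Removing capacities.} Assume that the instance is feasible. As in the standard reduction to $b$-matching, replace each arc $e=(v,v')$ by a new vertex $w_e$ of demand $u_e$ and two uncapacitated arcs: $(v,w_e)$ of cost $c_e$, and $(v',w_e)$ of cost $0$. Decrease the demand of $v'$ by $u_e$. The two arcs carry $f_e$ and $u_e-f_e$.

From now on $G$, $c$ and $d$ refer to the new instance. It has $m$ arcs and, after discarding isolated vertices, at most $2m$ vertices. Fix an integral optimal flow $x^*$ and the slacks $s^*_e=c_e+y_v-y_{v'}\ge0$, for $e=(v,v')$, of an integral basic optimal dual solution $y$. Then $x^*_e\le U$, $s^*_e\le5mC$ and $x^*_es^*_e=0$.

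Cycles below are simple cycles of the underlying undirected multigraph, with a direction of traversal. For a vector $g$ indexed by arcs and a cycle $Q$, let $g(Q)$ be the sum of $g$ over the forward arcs of $Q$ minus its sum over the backward arcs. Note that $c(Q)=s^*(Q)$.

\paragraph{Method overview.} Let $\Gamma$ be the smallest power of two that is at least $64m^3$. We maintain an integer $t$ and an integer \emph{level} $p_e$ for each arc, and write $q_e=t-p_e$.

\begin{invariant}\label{inv:levels}
For every arc, $x^*_e\le\Gamma^{p_e}$ and $s^*_e\le\Gamma^{q_e}$.
\end{invariant}

Initially $p_e=\lceil\log_\Gamma U\rceil$ and $q_e=\lceil\log_\Gamma(5mC)\rceil$ for all arcs. Let $t_0$ be the initial value of $t$. A round decreases $t$ by one, and for each arc decreases exactly one of $p_e$ and $q_e$. We stop when $t=-1$.

\subsection{The Window Problem}

Fix a round and a level $j$ that is attained by some arc, and put $\lambda=t-j$. An arc is \emph{heavy} if $p_e\ge j+2$, it is \emph{light} if $p_e\le j-2$, and it is in the \emph{window} $E_j$ otherwise. Let $G_j$ be obtained from $G$ by contracting the heavy arcs, deleting the light arcs and discarding isolated vertices. It may have loops.

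We measure flow in units of $\Gamma^{j-2}$ and cost in units of $\Gamma^{\lambda-2}$, and write $\bar x=x^*/\Gamma^{j-2}$ and $\bar s=s^*/\Gamma^{\lambda-2}$. By Invariant~\ref{inv:levels},
\begin{equation}\label{eq:window}
\bar x\le1\text{ on light arcs},\qquad\bar s\le1\text{ on heavy arcs},\qquad\bar x,\bar s\le\Gamma^3\text{ on }E_j.
\end{equation}
Our task is to show, for each arc of level $j$, that $\bar x_e\le\Gamma$ or $\bar s_e\le\Gamma$.

We first construct short demands and costs for $G_j$. For each component $X$ of the heavy arcs, let
\[
d'(X)=\sum_{v\in X}\lfloor d_v/\Gamma^{j-2}\rfloor.
\]
Let $c'_e=\lfloor c_e/\Gamma^{\lambda-2}\rfloor$. Let $F$ be a spanning forest of the heavy arcs, and let $\pi$ be integer potentials with $c'_e+\pi_v-\pi_{v'}=0$ for all $e=(v,v')\in F$.

\begin{lemma}[Window data]\label{lem:data}
Suppose we are given $G_j$, and the residues modulo $\Gamma^4$ of $d'$ on its vertices, of $c'$ on $E_j$, and of $\pi$ on the endpoints of the arcs in $E_j$. In $\tO(|E_j|)$ time we can compute integer demands $\hat d$ and costs $\hat c$ on $G_j$, of absolute value at most $\Gamma^4$, such that:
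\begin{enumerate}
\item some $\tilde x\in\R^{E_j}$ routes $\hat d$ in $G_j$ and satisfies $|\tilde x_e-\bar x_e|\le4m$ for all $e\in E_j$;
\item every cycle $Q$ of $G_j$ satisfies $|\hat c(Q)-\bar s(Q)|\le2m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compare $d'$ with the demand that $\bar x$ routes in $G_j$. In $\ell_1$ norm, rounding accounts for a difference of at most $2m$, and by~\eqref{eq:window} the light arcs account for at most another $2m$. In particular $|d'(X)|\le m\Gamma^3+4m<\Gamma^4/2$, so $d'(X)$ is determined by its residue.

In each connected component of $G_j$, subtract the sum of $d'$ over the component from one of its vertices, and call the result $\hat d$. The difference between $\hat d$ and the demand routed by $\bar x$ now has $\ell_1$ norm at most $8m$, and sums to zero on each component. Routing this difference along a spanning forest gives $\tilde x$.

For $e=(v,v')\in E_j$, let $c''_e=c'_e+\pi_v-\pi_{v'}$. A cycle $Q$ of $G_j$ extends, through paths of $F$, to a cycle $Q^+$ of $G$ with $c''(Q)=c'(Q^+)$. Since $c(Q^+)=s^*(Q^+)$, the numbers $c'(Q^+)$ and $\bar s(Q^+)$ differ by at most $m$. By~\eqref{eq:window}, $\bar s(Q^+)$ and $\bar s(Q)$ differ by at most $m$. Hence $|c''(Q)-\bar s(Q)|\le2m$.

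Take a spanning forest of $G_j$. Define $\hat c_e=0$ on its arcs, and $\hat c_e=c''(Q_e)$ on every other arc $e$, where $Q_e$ is the fundamental cycle that traverses $e$ forward. Then $\hat c(Q)=c''(Q)$ for all cycles $Q$. Moreover $|\hat c_e|\le m\Gamma^3+2m<\Gamma^4/2$, so $\hat c$ can be computed modulo $\Gamma^4$, using potentials on this forest.
\end{proof}

Let $\theta=16m^2$. The \emph{window problem} is
\begin{equation}\label{eq:winprob}
\min\Big\{\sum_{e\in E_j}\big(\hat c_ex_e-\theta\min\{x_e,\theta\}\big):\ x\text{ routes }\hat d\text{ in }G_j,\ \ -4m\le x_e\le2\Gamma^3\Big\}.
\end{equation}
It is feasible, because $\tilde x$ satisfies its constraints. Each term is convex with two linear pieces. So after replacing each arc by two parallel arcs and shifting the lower bounds, it is a minimum cost flow problem with polynomially bounded data.

\subsection{Making Progress}

The second term in~\eqref{eq:winprob} rewards the first $\theta$ units of flow on each arc. An arc that collects the whole reward must have a small optimal slack, and an arc that does not must have a small optimal flow.

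\begin{lemma}[Progress lemma]\label{lem:flowprogress}
Let $x$ be an optimal solution of~\eqref{eq:winprob}, and let $e\in E_j$. If $x_e\ge\theta$ then $\bar s_e\le\Gamma$. If $x_e<\theta$ then $\bar x_e\le\Gamma$.
\end{lemma}
\begin{proof}
Decompose the circulation $\tilde x-x$ into at most $m$ cycle flows, each agreeing with it in sign on every arc. Consider one of these cycles $Q$ whose value $\nu$ exceeds $8m$. Each forward arc $a$ of $Q$ has $\tilde x_a\ge x_a+\nu>4m$. Therefore $\bar x_a>0$ and $\bar s_a=0$, and Lemma~\ref{lem:data} gives
\[
\hat c(Q)\le2m-\sum_{a\text{ backward}}\bar s_a.
\]
Pushing a small amount of flow along $Q$ keeps $x$ feasible, so it cannot decrease the objective. Let $N^+$ be the number of forward arcs with $x_a<\theta$, and let $N^-$ be the number of backward arcs with $x_a\le\theta$. The objective changes at rate $\hat c(Q)-\theta N^++\theta N^-$, and hence
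\begin{equation}\label{eq:cycle}
\theta N^++\sum_{a\text{ backward}}\bar s_a\le2m+\theta N^-.
\end{equation}

Suppose that $x_e\ge\theta$. We may assume $\bar s_e>0$, so that $\bar x_e=0$ and $x_e-\tilde x_e\ge\theta-4m\ge12m^2$. Then $e$ is a backward arc of a cycle of value at least $12m$. For this cycle, \eqref{eq:cycle} gives $\bar s_e\le2m+m\theta\le\Gamma$.

Now suppose that $x_e<\theta$ but $\bar x_e>\Gamma$. Then $\tilde x_e-x_e>\Gamma-4m-\theta\ge44m^3$, so $e$ is a forward arc of a cycle of value $\nu>44m^2$. Every backward arc $a$ of this cycle has $x_a\ge\tilde x_a+\nu>\theta$. Thus $N^-=0$ and $N^+\ge1$, and~\eqref{eq:cycle} gives $\theta\le2m$, a contradiction.
\end{proof}

A round solves the window problems of all attained levels. For each arc $e$, it then looks at the solution $x$ for the level $j=p_e$. It decreases $q_e$ if $x_e\ge\theta$, and decreases $p_e$ otherwise. By Lemma~\ref{lem:flowprogress}, this preserves Invariant~\ref{inv:levels}.

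\subsection{Wrapping Up}

It remains to supply the input of Lemma~\ref{lem:data} without scanning the contracted arcs. The heavy arcs have two descriptions,
\[
\{e:p_e\ge j+2\}=\{e:q_e\le\lambda-2\}.
\]
For fixed $j$ the first set only shrinks over time, and for fixed $\lambda$ the second only grows. The demands $d'$ depend on $j$, while the costs $c'$ depend on $\lambda$. So we keep one data structure for each $j$ and one for each $\lambda$.

\begin{lemma}\label{lem:ds}
The inputs of Lemma~\ref{lem:data}, for all levels and all rounds, can be produced in $\tO(m)\cdot t_0$ total time.
\end{lemma}
\begin{proof}
Both $j$ and $\lambda$ range over $O(t_0)$ values. Store $d$ and $c$ in two's complement. The residue of $\lfloor d_v/\Gamma^{j-2}\rfloor$ modulo $\Gamma^4$ is then a block of $O(\log m)$ consecutive bits of $d_v$, padded if necessary. The same holds for the residue of $c'_e$.

For each $j$, maintain the components of $\{e:p_e\ge j+2\}$ under deletions, using the deterministic connectivity structure of~\cite{HDT01}. Store a component label for each vertex and the residue of $d'(X)$ for each component $X$. When a component splits, relabel the smaller part, recompute its sum, and obtain the other sum by subtraction.

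For each $\lambda$, maintain a spanning forest of $\{e:q_e\le\lambda-2\}$ under insertions, together with its potentials $\pi$ modulo $\Gamma^4$. When an arc joins two trees, shift the potentials of the smaller tree.

In either structure, a vertex is in the smaller part $O(\log m)$ times. So each structure takes $\tO(m)$ time in total. Each decrease of $p_e$ or $q_e$ updates at most one structure. Finally, in each round an arc belongs to at most three windows, and its data are obtained with a constant number of lookups.
\end{proof}

\begin{theorem}\label{thm:flow}
Given a directed graph with $m$ arcs, integer demands, integer capacities at most $U$ and integer costs at most $C$ in absolute value, a deterministic algorithm finds a minimum cost flow, or determines that no feasible flow exists, in $m^{1+o(1)}\log(UC)$ time.
\end{theorem}
\begin{proof}
Test feasibility by Lemma~\ref{lem:feas}, remove the capacities, and run $t_0+1=O(\log(UC))$ rounds. The window problems of one round have $O(m)$ arcs in total and polynomially bounded data. So a single call to Theorem~\ref{thm:flowsolver} on their disjoint union solves all of them. Together with Lemmas~\ref{lem:data} and~\ref{lem:ds}, this gives the stated time for the rounds.

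At the end $t=-1$. Let $E^*=\{e:p_e\ge0\}$. By Invariant~\ref{inv:levels} and integrality, $x^*_e=0$ for $e\notin E^*$ and $s^*_e=0$ for $e\in E^*$. Hence some nonnegative flow supported on $E^*$ routes $d$, and every such flow is optimal by complementary slackness. Every nonnegative flow that routes $d$ is at most $U$ on each arc, so we can find one supported on $E^*$ by Lemma~\ref{lem:feas}.
\end{proof}

\appendix

\section{Deferred Proofs}

\subsection{Proof of Lemma~\ref{lem:inv}}\label{app:inv}

\begin{proof}
Pad $H$ with an identity block so that $n$ is a power of two. For $n=1$, use integer division. Otherwise write
\[
H=\begin{pmatrix}A&B\\B^\top&C\end{pmatrix},\qquad
H^{-1}=\begin{pmatrix}A^{-1}+A^{-1}BS^{-1}B^\top A^{-1}&-A^{-1}BS^{-1}\\-S^{-1}B^\top A^{-1}&S^{-1}\end{pmatrix},
\]
where $S=C-B^\top A^{-1}B$. The matrices $A$ and $S^{-1}$ are principal submatrices of $H$ and $H^{-1}$. So the eigenvalues of $A$ and $S$ lie in $[1/\kappa,\kappa]$, and $\|B\|\le\kappa$.

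Let $\eta'=\eta/(c_0\kappa^8)$ for a large constant $c_0$. Recursively compute $X_A$ within $\eta'$ of $A^{-1}$. Round $C-B^\top X_AB$ to a symmetric matrix $\widetilde S$ with $\|\widetilde S-S\|\le2\kappa^2\eta'$. The eigenvalues of $\widetilde S$ lie in $[1/(2\kappa),2\kappa]$, and $\|\widetilde S^{-1}-S^{-1}\|\le4\kappa^4\eta'$. Recursively compute $X_S$ within $\eta'$ of $\widetilde S^{-1}$.

Substitute $X_A$ and $X_S$ into the formula for $H^{-1}$, and round. Each term is a product of at most five factors of norm at most $2\kappa$. So the total error is $O(\kappa^8\eta')$, which is at most $\eta$.

At depth $i\le\log_2n$, the parameter $\kappa$ has grown by a factor of at most $2^i$, and $\log(1/\eta)$ has grown by $O(i\log(n\kappa))$. All numbers therefore have $\tO(\log(\kappa/\eta))$ bits. There are $2^i$ calls at depth $i$, each with $O(1)$ multiplications of matrices of dimension $n/2^{i+1}$.
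\end{proof}

\subsection{Proof of Lemma~\ref{lem:modular}}\label{app:exact}

\begin{proof}
A nonzero subdeterminant is divisible by at most $\ell$ primes. So $M$ has the same rank over the rationals as it has modulo one of the first $\ell+1$ primes. Modulo each of these primes, find a nonsingular submatrix of maximum size with $\tO(n^\omega)$ field operations~\cite{IMH82}, and keep the largest one.

After scaling $r$ to be integral, $\det M_{IJ}$ and the numerators in Cramer's rule are $O(\ell)$-bit integers. Compute them modulo $O(\ell)$ primes that do not divide $\det M_{IJ}$, and recover them by Chinese remaindering. All primes used have $O(\log\ell)$ bits, and fast multi-modular reduction and reconstruction cost $\tO(\ell)$ per number~\cite{GG13}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:feas}}\label{app:feas}

\begin{proof}
Adding a source and a sink gives a maximum flow problem with $m'=O(m)$ arcs, whose capacities have $\ell=O(\log(mU))$ bits. We use bit scaling~\cite{Gab85}. Phase $i$ reveals the next bit of every capacity, doubles the current flow, and augments it to a maximum flow. The augmentation has value at most $m'$. So we may cap all residual capacities at $m'$ and apply Theorem~\ref{thm:flowsolver}. This gives an increment $g^{(i)}$ with $|g^{(i)}_e|\le m'$.

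No long numbers are needed during the phases. A residual capacity that is at least $m'$ after one phase is at least $2m'-m'$ after the next, so it suffices to store its minimum with $m'$. The final flow is $\sum_i2^{\ell-i}g^{(i)}$. We compute it at the end, propagating carries from the least significant position, in $O(\ell)$ word operations per arc.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AMV20} K.~Axiotis, A.~M\k{a}dry, and A.~Vladu. Circulation control for faster minimum cost flow in unit-capacity graphs. In \emph{FOCS}, 2020.
\bibitem{Bra20} J.~van den Brand. A deterministic linear program solver in current matrix multiplication time. In \emph{SODA}, 2020.
\bibitem{BCK23} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. In \emph{FOCS}, 2023.
\bibitem{CKL22} L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.
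\bibitem{Chu15} S.~Chubanov. A polynomial projection algorithm for linear feasibility problems. \emph{Math. Program.}, 153, 2015.
\bibitem{CLS19} M.~B. Cohen, Y.~T. Lee, and Z.~Song. Solving linear programs in the current matrix multiplication time. In \emph{STOC}, 2019.
\bibitem{DNV20} D.~Dadush, B.~Natura, and L.~A. V\'egh. Revisiting Tardos's framework for linear programming: faster exact solutions using approximate solvers. In \emph{FOCS}, 2020.
\bibitem{DVZ20} D.~Dadush, L.~A. V\'egh, and G.~Zambelli. Rescaling algorithms for conic feasibility. \emph{Math. Oper. Res.}, 45, 2020.
\bibitem{DDH07} J.~Demmel, I.~Dumitriu, and O.~Holtz. Fast linear algebra is stable. \emph{Numer. Math.}, 108, 2007.
\bibitem{EK72} J.~Edmonds and R.~M. Karp. Theoretical improvements in algorithmic efficiency for network flow problems. \emph{J. ACM}, 19, 1972.
\bibitem{FRT85} R.~M. Freund, R.~Roundy, and M.~J. Todd. Identifying the set of always-active constraints in a system of linear inequalities by a single linear program. MIT Sloan working paper, 1985.
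\bibitem{Gab85} H.~N. Gabow. Scaling algorithms for network problems. \emph{J. Comput. Syst. Sci.}, 31, 1985.
\bibitem{GG13} J.~von zur Gathen and J.~Gerhard. \emph{Modern Computer Algebra}. Cambridge University Press, 3rd edition, 2013.
\bibitem{GPV23} M.~Ghadiri, R.~Peng, and S.~S. Vempala. The bit complexity of efficient continuous optimization. In \emph{FOCS}, 2023. arXiv:2304.02124.
\bibitem{GSW16} A.~M. Gleixner, D.~E. Steffy, and K.~Wolter. Iterative refinement for linear programming. \emph{INFORMS J. Comput.}, 28, 2016.
\bibitem{HDT01} J.~Holm, K.~de Lichtenberg, and M.~Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. \emph{J. ACM}, 48, 2001.
\bibitem{IMH82} O.~H. Ibarra, S.~Moran, and R.~Hui. A generalization of the fast LUP matrix decomposition algorithm and applications. \emph{J. Algorithms}, 3, 1982.
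\bibitem{JSWZ21} S.~Jiang, Z.~Song, O.~Weinstein, and H.~Zhang. A faster algorithm for solving general LPs. In \emph{STOC}, 2021.
\bibitem{Kar84} N.~Karmarkar. A new polynomial-time algorithm for linear programming. \emph{Combinatorica}, 4, 1984.
\bibitem{Kha79} L.~G. Khachiyan. A polynomial algorithm in linear programming. \emph{Dokl. Akad. Nauk SSSR}, 244, 1979.
\bibitem{Knu70} D.~E. Knuth. The analysis of algorithms. In \emph{Proc. ICM}, 1970.
\bibitem{NSV11} A.~Novocin, D.~Stehl\'e, and G.~Villard. An LLL-reduction algorithm with quasi-linear time complexity. In \emph{STOC}, 2011.
\bibitem{Orl93} J.~B. Orlin. A faster strongly polynomial minimum cost flow algorithm. \emph{Oper. Res.}, 41, 1993.
\bibitem{PS22} J.~Pe\~na and N.~Soheili. Projection and rescaling algorithm for finding maximum support solutions to polyhedral conic systems. \emph{Math. Oper. Res.}, 47, 2022.
\bibitem{Ren88} J.~Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. \emph{Math. Program.}, 40, 1988.
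\bibitem{Sch71} A.~Sch\"onhage. Schnelle Berechnung von Kettenbruchentwicklungen. \emph{Acta Informatica}, 1, 1971.
\bibitem{Sch86} A.~Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.
\bibitem{SP26} Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390, 2026.
\bibitem{Tar85} \'E.~Tardos. A strongly polynomial minimum cost circulation algorithm. \emph{Combinatorica}, 5, 1985.
\bibitem{Tar86} \'E.~Tardos. A strongly polynomial algorithm to solve combinatorial linear programs. \emph{Oper. Res.}, 34, 1986.
\bibitem{Vai89} P.~M. Vaidya. Speeding-up linear programming using fast matrix multiplication. In \emph{FOCS}, 1989.
\bibitem{VY96} S.~A. Vavasis and Y.~Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. \emph{Math. Program.}, 74, 1996.
\end{thebibliography}

\end{document}
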